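\documentclass[a4paper,12pt]{amsart}

\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\dra}{\dashrightarrow}

\title[Unirationality and abelian fibrations]{On the unirationality of manifolds with del Pezzo and abelian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a rationally connected complex projective manifold is unirational if its curve classes are spanned by curves in the general fibres of conic bundles, del Pezzo fibrations of degree at least $2$, and abelian fibrations. In particular every smooth hypersurface of bidegree $(3,3)$ in $\PP^2\times\PP^3$ is unirational, which answers a question of Catanese, Oguiso and Verra. We also show that a conic bundle, or a del Pezzo fibration of degree at least $2$, is unirational whenever it has a primitive rational self-map.
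\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic zero. Varieties are projective and geometrically integral, and maps are defined over $k$.

A \emph{fibration} is a dominant rational map $\pi:X\dra B$ such that $k(B)$ is algebraically closed in $k(X)$. Its generic fibre is a variety over $k(B)$, defined up to birational equivalence. A \emph{self-map} is a dominant rational map $g:X\dra X$, of any degree. It \emph{preserves} $\pi$ if $g^*k(B)\subset k(B)$.

\begin{defin}
A variety $V$ over a field $E$ is {\bf of Segre type} if it becomes unirational over its own function field $E(V)$. A {\bf Segre fibration} is a fibration whose generic fibre is of Segre type. An {\bf abelian fibration} is a surjective morphism whose geometric generic fibre is an abelian variety, for instance a curve of genus one.
\end{defin}

By specialization, a variety $V$ of Segre type is unirational over every extension of $E$ over which it has a point in a certain fixed dense open subset. The name refers to Segre's theorem on cubic surfaces \cite{Seg43}. The following are of Segre type:
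\begin{itemize}
\item projective spaces and smooth quadrics;
\item smooth cubic hypersurfaces and smooth intersections of two quadrics of dimension $\geq 2$, since these are unirational once they have a rational point (\cite{Ko02}, \cite[Proposition 2.3]{CSS87});
\item del Pezzo surfaces of degree $\geq 2$. Here it suffices to have a rational point outside the exceptional curves and, in degree $2$, outside the ramification curve (\cite[Theorem 29.4]{Man86}, \cite{STV14}).
\end{itemize}

Whether every rationally connected complex variety is unirational is a long-standing problem, and Segre fibrations over rational varieties are the classical test cases. By the criterion of Enriques, such a fibration is unirational exactly when it has a unirational multisection. The difficulty is to find one.

Koll\'ar and Mella \cite{KM17} did so for conic bundle surfaces with a rational point and at most $7$ singular fibres, hence for complex conic bundles over $\PP^2$ with discriminant of degree $\leq 8$. Massarenti treated many quadric bundles \cite{Mas22a}, and general divisors of bidegree $(3,2)$ in $\PP^m\times\PP^2$ for $m\geq 3$ \cite{Mas22b}. In high degree there are special unirational conic bundles \cite{MM21}, but the very general one is expected not to be unirational; see \cite{DJR26} for recent evidence.

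Catanese, Oguiso and Verra \cite{COV15} showed that the Ueno-type fourfold $X_{4,6}$ is birational to a hypersurface of bidegree $(3,3)$ in $\PP^2\times\PP^3$. This particular cubic surface bundle has sections, and so it is unirational. They asked whether the very general hypersurface of that bidegree, which has no rational section, is unirational, and whether it is rational. Krylov and Okada \cite{KO17} proved that it is not even stably rational (see also \cite{Pi23}). To our knowledge, its unirationality has remained open.

We settle it by means of a general criterion, which is our main result.

\begin{theorem}\label{main}
Let $X$ be a smooth variety, and let $\pi_i:X\to B_i$, $1\leq i\leq r$, be morphisms, each of which is a Segre fibration or an abelian fibration. Assume that a line bundle on $X$ is numerically trivial if it is numerically trivial on the general fibres of every $\pi_i$.

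Then the general fibres of the maximal rationally connected fibration of $X_{\bar k}$ are unirational. If $X$ is rationally connected, then $X$ is of Segre type. In that case $X$ is unirational over every extension $k'$ of $k$ for which $X(k')$ is Zariski dense, and in particular over $\bar k$.
\end{theorem}

No section or multisection is required, and there is no condition on the dimensions or on the singular fibres. Here are some families to which the criterion applies.

\begin{theorem}\label{products}
Let $P=\PP^{n_1}\times\dots\times\PP^{n_r}$, $r\geq 2$, and let $X$ be a smooth variety of dimension $\geq 3$ of one of the following kinds:
\begin{enumerate}
\item a hypersurface in $P$ of multidegree $(d_1,\dots,d_r)$, where $n_i\geq 2$ and $1\leq d_i\leq 3$ for all $i$;
\item a complete intersection in $P$ of two hypersurfaces whose multidegrees have entries in $\{1,2\}$, where $n_i\geq 3$ for all $i$;
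\item a double cover of $P$ branched along a hypersurface whose multidegree has entries in $\{2,4\}$.
\end{enumerate}
Then either $K_X$ is trivial, or $X$ is of Segre type.

In particular, every smooth hypersurface of bidegree $(3,3)$ in $\PP^2\times\PP^3$ is unirational over $\bar k$.
\end{theorem}

The list also contains conic bundle threefolds beyond the bounds of \cite{KM17}. The hypersurfaces of bidegree $(3,2)$ in $\PP^2\times\PP^2$ have a discriminant of degree $9$ in $\PP^2$. The double covers of $(\PP^1)^3$ branched in multidegree $(4,4,2)$ have a discriminant of bidegree $(8,8)$ in $\PP^1\times\PP^1$.

Ueno-type manifolds are studied both for their unirationality and for their primitive automorphisms \cite{OT15}. Following Zhang \cite{Zh09}, call a set of self-maps of $X$ \emph{primitive} if no fibration $X\dra B$ with $0<\dim B<\dim X$ is preserved by all its members. The two properties turn out to be directly related.

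\begin{theorem}\label{dynamics}
Let $k$ be algebraically closed, and let $X$ be a variety having a Segre fibration with fibres of positive dimension. Then $X$ is unirational if and only if the set of its self-maps is primitive. In particular, $X$ is unirational if it has one primitive self-map.
\end{theorem}

We do not decide whether rational connectedness implies unirationality in general. The following cases lie just outside our method.

\begin{question}\label{q1}
Is the general complex hypersurface of bidegree $(4,3)$ in $\PP^2\times\PP^3$ unirational?
\end{question}

\begin{question}
Is every del Pezzo surface of degree $1$ of Segre type?
\end{question}

The proof of Theorem \ref{main} has two steps. First we attach to any variety a canonical fibration $\sigma:X\dra Z$ with unirational general fibres. It contracts the fibres of all Segre fibrations, and it is preserved by all self-maps. Then we study the line bundle $L\subset\Omega_X^{\dim Z}$ defined by $\sigma$. It is trivial on the general fibres of a Segre fibration. On the general fibres of an abelian fibration it is invariant under a multiplication map, hence numerically trivial. So $L$ is numerically trivial on $X$, and this forces $\sigma$ to contract the free rational curves.

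The closest earlier argument is in \cite{KM17}, where a rational conic on a surface is turned into a multisection by applying the Bertini involution or the doubling map of an elliptic pencil. Multiplication maps on genus one fibrations were used before to produce rational points, for example in \cite{HT00}. Our construction of $\sigma$ uses an argument of maximal dimension, modelled on the construction of the maximal rationally connected fibration in \cite{Ca92} and \cite{KMM92}.

Theorem \ref{products} is proved in Section 3. In Section 4 we make the construction explicit for general fourfolds of bidegree $(3,3)$: a single rational point then suffices for unirationality, and over $\bar k$ there is a parametrization of degree $162$. Section 5 proves Theorem \ref{dynamics} and returns to Ueno-type manifolds.

\section{Proof of Theorem \ref{main}}

For the first three lemmas, $X$ is any variety of dimension $n$, and $K:=k(X)$.

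A \emph{family of self-maps} is a rational map
$$\Phi:X\times\AAA^N\dra X,\qquad N\geq 0,$$
such that $x\mapsto\Phi(x,t)$ is dominant for general $t$. It induces an embedding $\Phi^*:K\to K(t)$, where $t=(t_1,\dots,t_N)$. If $\Phi$ and $\Psi$ are families, so is
$$(\Phi\circ\Psi)(x,s,t):=\Phi(\Psi(x,s),t).$$
Define the subfield
\begin{equation}\label{field}
F:=\{u\in K\mid \Phi^*u\in K\ \text{for every family of self-maps }\Phi\}.
\end{equation}
Thus $u\in F$ if $u(\Phi(x,t))$ is independent of $t$ for every $\Phi$.

\begin{lemma}\label{invariant}
The field $F$ is algebraically closed in $K$, and $g^*F\subset F$ for every self-map $g$.
\end{lemma}

\begin{proof}
If $u\in K$ is algebraic over $F$, then $\Phi^*u\in K(t)$ is algebraic over $K$, hence lies in $K$. If $u\in F$, then $\Phi^*(g^*u)=(g\circ\Phi)^*u$ lies in $K$, because $g\circ\Phi$ is a family.
\end{proof}

So $F=k(Z)$ for a fibration $\sigma:X\dra Z$ preserved by all self-maps. We set $q:=\dim Z$. By \eqref{field}, for each family $\Phi$ there is a dominant rational map $\psi:X\dra Z$ with
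\begin{equation}\label{psi}
\sigma(\Phi(x,t))=\psi(x).
\end{equation}

\begin{lemma}\label{sweep}
There are a family $\Phi$ and a dense open set $U\subset X$ such that, for every extension $k'$ of $k$ and every $x\in U(k')$, the map $t\mapsto\Phi(x,t)$ dominates the fibre of $\sigma$ over $\psi(x)$. In particular, the general geometric fibres of $\sigma$ are unirational.
\end{lemma}

\begin{proof}
Fixing $x$ to be the generic point, we view a family $\Phi$ as a rational map $\AAA^N_K\dra X_K$. Let $V_\Phi\subset X_K$ be the closure of its image. It is geometrically integral, and its formation commutes with field extensions. Choose $\Phi$ such that $m:=\dim V_\Phi$ is maximal.

We claim that $V_\Phi$ is defined over $F$. Let $K_0\subset K$ be the residue field of the point of the Hilbert scheme of $X$ determined by $V_\Phi$. Take any family $\Psi$, with parameters $s$. Let $V'\subset X_{K(s)}$ be the closure of the image of
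$$t\mapsto\Phi(\Psi(x,s),t).$$
Then $V'$ is the base change of $V_\Phi$ along $\Psi^*:K\to K(s)$, so it has dimension $m$. It is contained in the base change of $V_{\Phi\circ\Psi}$ along the inclusion $K\subset K(s)$, which is integral of dimension at most $m$. Hence these two subvarieties are equal. The Hilbert point of $V'$ is therefore a $K$-point, which means that $\Psi^*K_0\subset K$. As $\Psi$ was arbitrary, $K_0\subset F$, as claimed.

Write $V_\Phi=V_0\times_FK$ with $V_0\subset X_F$. Since $\Phi$ is dominant, so is the projection $V_0\to X$. Hence $K$ embeds over $k$ in $F(V_0)$, and
$$n\leq q+m.$$
On the other hand, by \eqref{psi}, $V_\Phi$ lies in the closure of the fibre of $\sigma$ over $\psi(x)$. This fibre is a base change of the generic fibre of $\sigma$, so it is integral of dimension $n-q$. It follows that $m=n-q$ and that $t\mapsto\Phi(x,t)$ dominates the fibre.

Finally, the fibres of $\sigma$ over a dense open subset of $Z$ are geometrically integral of dimension $n-q$. For $x$ in a dense open subset of $X$, the map $t\mapsto\Phi(x,t)$ is defined and has generic rank $n-q$. This gives $U$.
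\end{proof}

\begin{lemma}\label{contract}
If $\pi:X\dra B$ is a Segre fibration, then $F\subset k(B)$. Moreover, $X$ is of Segre type if and only if $q=0$.
\end{lemma}

\begin{proof}
Let $V$ be the generic fibre of $\pi$, a variety of dimension $e$ over $E:=k(B)$ with function field $K$. We may assume $e>0$. By hypothesis there is a dominant map $\AAA^e_K\dra V_K$. We regard it as a rational map $\Psi:V\times\AAA^e\dra V$ over $E$, whose differential $d_2\Psi$ in the second variable is generically invertible.

Choose a dominant map $\alpha:V\dra\AAA^e$ over $E$. With one more parameter $s$, set
$$\Phi(x,t,s):=\Psi(x,t+s\alpha(x)).$$
Put $t'=t+s\alpha(x)$. The differential of $\Phi$ with respect to $x$ is
$$d_1\Psi(x,t')+s\,d_2\Psi(x,t')\circ d\alpha(x).$$
In the independent variables $x,t',s$, its determinant is a polynomial in $s$ whose coefficient of $s^e$ is nonzero. So $\Phi$ is a family of self-maps of $V$, and therefore of $X$.

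If $u\in F$, then $u(\Psi(x,t'))$ is independent of $t'$. Thus $u$ becomes constant on $V_K$, and hence $u\in E$.

If $X$ is of Segre type, the first assertion applied to $X\to\operatorname{Spec}k$ gives $q=0$. The converse is Lemma \ref{sweep}, applied to the generic point of $X$.
\end{proof}

From now on $X$ is smooth. Choose a transcendence basis $u_1,\dots,u_q$ of $F$ over $k$, and define
\begin{equation}\label{omega}
\omega:=du_1\wedge\dots\wedge du_q .
\end{equation}
The line $K\omega$ does not depend on the basis, and by Lemma \ref{invariant} it is preserved by every self-map. Let $L\subset\Omega^q_X$ be the saturated subsheaf of rank one with generic stalk $K\omega$. It is reflexive, hence a line bundle.

\begin{lemma}\label{segrefibre}
If a morphism $\pi:X\to B$ is a Segre fibration, then $L$ is trivial on its general fibres.
\end{lemma}

\begin{proof}
By Lemma \ref{contract}, $\omega$ is the pull-back of a rational form $\omega_B$ on $B$. Choose a smooth dense open set $B^\circ\subset B$ over which $\pi$ is smooth, and on which $\omega_B$ is regular and nowhere zero. Then $\omega$ is regular and nowhere zero on $\pi^{-1}(B^\circ)$, so it trivializes $L$ there.
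\end{proof}

\begin{lemma}\label{abelianfibre}
If $\pi:X\to B$ is an abelian fibration, then $L$ is numerically trivial on its general fibres.
\end{lemma}

\begin{proof}
The generic fibre $T$ is a torsor under its Albanese variety. Choose a closed point of $T$, with geometric points $p_1,\dots,p_d$, and set
$$g(p):=p+\sum_{j=1}^d(p-p_j).$$
This morphism $T\to T$ is defined over $k(B)$. Geometrically it is multiplication by $d+1$ followed by a translation. Over a suitable dense open set $B^\circ\subset B$ it extends to a finite \'etale $B^\circ$-morphism
$$g:X^\circ\to X^\circ,\qquad X^\circ:=\pi^{-1}(B^\circ),$$
which has the same form on every geometric fibre.

The isomorphism $g^*\Omega^q_{X^\circ}\to\Omega^q_{X^\circ}$ identifies $g^*L$ with $L$ at the generic point, since $g$ preserves $K\omega$. Both subsheaves are saturated, as $g$ is \'etale. Hence $g^*L\cong L$ on $X^\circ$.

On the N\'eron--Severi group of a geometric fibre $A$, the map $g^*$ is multiplication by $(d+1)^2>1$. So $L|_A$ is numerically trivial.
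\end{proof}

\begin{lemma}\label{mrc}
If $L$ is numerically trivial, then $\sigma$ is, up to birational equivalence, the maximal rationally connected fibration of $X$.
\end{lemma}

\begin{proof}
We extend $X$, $\sigma$ and $L$ to an uncountable algebraically closed field. By Lemma \ref{sweep}, a very general fibre of $\sigma$ is unirational, so it lies in a fibre of the maximal rationally connected fibration. It remains to prove that $u_1,\dots,u_q$ are constant on a general fibre $M$ of the latter. We may assume $q>0$.

The variety $M$ is smooth, projective and rationally connected, with trivial normal bundle. Two general points of $M$ are therefore joined by a curve $\nu:\PP^1\to X$ such that all summands of $\nu^*T_X$ have degree $\geq 0$ (see \cite[IV.3 and IV.5]{Ko96}). This curve meets the open set where the $u_j$ are regular and their differentials are independent.

Contraction of forms with the tangent vector of $\nu$ gives a homomorphism
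$$\hol_{\PP^1}(2)\cong T_{\PP^1}\otimes\nu^*L\longrightarrow\nu^*\Omega_X^{q-1}.$$
All summands of the target have degree $\leq 0$, so it vanishes. By \eqref{omega}, this means that each $u_j\circ\nu$ is constant.
\end{proof}

Under the hypotheses of Theorem \ref{main}, Lemmas \ref{segrefibre} and \ref{abelianfibre} show that $L$ is numerically trivial. By Lemma \ref{mrc}, $\sigma$ is the maximal rationally connected fibration, and by Lemma \ref{sweep} its general fibres are unirational. If $X$ is rationally connected, then $q=0$, and the remaining assertions follow from Lemmas \ref{contract} and \ref{sweep}. This proves Theorem \ref{main}. \qed

\section{Hypersurfaces in products and their unirationality}

We first add one class to the examples listed in the introduction.

\begin{lemma}\label{doublespace}
A double cover $V$ of $\PP^m$, $m\geq 2$, branched along a smooth quartic is of Segre type.
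\end{lemma}

\begin{proof}
Let $\ell\subset\PP^m$ be a line over the ground field which is transverse to the quartic. The planes through $\ell$ define a fibration $V\dra\PP^{m-2}$. By Bertini's theorem its generic fibre is a del Pezzo surface of degree $2$, so it is a Segre fibration.

By Lemma \ref{contract}, an element of the field \eqref{field} of $V$ is a rational function on $\PP^m$ which is constant on the planes through $\ell$. This holds for a Zariski dense set of lines $\ell$, so the function is constant. We conclude by Lemma \ref{contract} again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{products}]
Let $H_1,\dots,H_r$ be the pull-backs to $X$ of the hyperplane classes. They span the rational N\'eron--Severi group of $X_{\bar k}$. To check this we may work over $\CC$. In cases (1) and (2) it is the Lefschetz theorem, in Sommese's form \cite[Theorem 7.1.1]{La04}. In case (3), the anti-invariant part of $H^2(X,\QQ)$ is the group $H^2_c$ of a local system on the complement of the branch divisor. This complement is smooth and affine of dimension $\geq 3$, so the group vanishes.

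Consider the projections
$$\pi_i:X\to\prod_{j\neq i}\PP^{n_j}.$$
Their generic fibres are smooth and of positive dimension. They are curves of genus one in the following situations:
\begin{itemize}
\item in case (1), when $n_i=2$ and $d_i=3$;
\item in case (2), when $n_i=3$ and both equations have degree $2$ on $\PP^{n_i}$;
\item in case (3), when $n_i=1$ and the branch divisor has degree $4$ on $\PP^{n_i}$.
\end{itemize}
Otherwise the generic fibre is a linear space or a quadric, or else it has dimension $\geq 2$ and is a cubic, an intersection of two quadrics or a quartic double space. All of these are of Segre type.

The class $\sum a_jH_j$ restricts to $a_iH_i$ on a general fibre of $\pi_i$, where $H_i$ is ample. So the numerical hypothesis of Theorem \ref{main} holds.

If every $\pi_i$ is a genus one fibration, then $K_X$ is trivial, by the adjunction or the ramification formula. If not, some $\pi_i$ has rationally connected general fibres and a rational base, so $X$ is rationally connected by \cite{GHS03}. Theorem \ref{main} then shows that $X$ is of Segre type.
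\end{proof}

In Picard number two the numerical hypothesis is automatic.

\begin{corollary}
Let $X$ be a smooth rationally connected variety of Picard number two. Suppose that $X$ has two morphisms with fibres of positive dimension, one a Segre fibration and the other an abelian fibration. Then $X$ is of Segre type.
\end{corollary}

\begin{proof}
The class $K_X$ is trivial on the general abelian fibres. It is not numerically trivial on the general fibres of the Segre fibration, which are uniruled. The divisor classes vanishing on the abelian fibres form a proper subspace, which must then be spanned by $K_X$. So only the zero class vanishes on both kinds of fibres.
\end{proof}

This covers, in every dimension, the conic bundles and del Pezzo fibrations of degree $\geq 2$ over a projective space whose total space $X$ is smooth of Picard number two, with $-K_X$ semiample of Iitaka dimension $\dim X-1$.

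\begin{rem}
A smooth rationally connected variety over $\CC(t)$ has a Zariski dense set of rational points, by \cite{GHS03} and \cite[IV.6.10]{Ko96}. Applying Theorem \ref{products} over $\CC(t)$ shows, for example, that every smooth complex hypersurface of multidegree $(d,3,3)$ in $\PP^1\times\PP^2\times\PP^3$ is unirational, for every $d$.
\end{rem}

\section{Special geometry of the fourfolds of bidegree $(3,3)$}

Let $X\subset\PP^2\times\PP^3$ be given by an equation $G(x,y)=0$ of bidegree $(3,3)$. Denote by $S_x\subset\PP^3$ the cubic surface over $x\in\PP^2$, and by $C_y\subset\PP^2$ the cubic curve over $y\in\PP^3$.

For a general point $(x,y)\in X$, the tangent line to $C_y$ at $x$ meets $C_y$ in one further point $\tau_x(y)$. This defines a self-map of degree $4$,
$$g(x,y):=(\tau_x(y),y).$$
We shall see that $g$ carries the fibres $S_x$ to multisections of $X\to\PP^2$.

\begin{lemma}\label{general}
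For $G$ in a dense open subset of the space of forms of bidegree $(3,3)$, the fourfold $X$ is smooth, no $C_y$ is the whole plane, and the following hold for every $x\in\PP^2(\bar k)$:
\begin{enumerate}
\item $S_x$ is an integral cubic surface, and is not a cone;
\item $C_y$ is singular at $x$ for only finitely many $y$;
\item a general line through $x$ is contained in no $C_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two assertions follow from Bertini's theorem and from the fact that ten general cubic surfaces have no common point. For the others, it suffices to show that for fixed $x$ each condition fails only in codimension $\geq 3$. We use that three distinct points of $\PP^3$ impose independent conditions on cubic forms.

(1) The reducible cubics and the cones each form a subset of dimension $12$ of the space $\PP^{19}$ of cubic surfaces.

(2) The three partial derivatives $\partial G/\partial x_j$ at $x$ are independent cubic forms in $y$. Fix seven planes in $\PP^3$, no four through a point. If the three forms vanish on a curve, they vanish at three distinct points of the union of these planes. Such a triple depends on $6$ parameters and imposes $9$ conditions.

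(3) The lines contained in some $C_y$ form a closed set. So if (3) fails, three fixed lines $\ell_1,\ell_2,\ell_3$ through $x$ satisfy $\ell_j\subset C_{y_j}$ for suitable points $y_j$. According as three, two or one of the $y_j$ are distinct, they depend on $9$, $6$ or $3$ parameters and impose $12$, $11$ or $9$ conditions.
\end{proof}

We obtain an exact analogue of Segre's theorem for these fourfolds.

\begin{theorem}
Let $X$ be as in Lemma \ref{general}. For every $x\in\PP^2(\bar k)$, the map $\tau_x:S_x\dra\PP^2$ is dominant of degree $27$. The fourfold $X$ is unirational over $k$ if and only if $X(k)\neq\emptyset$. Over $\bar k$ there is a dominant rational map $\PP^4\dra X$ of degree $162$.
\end{theorem}

\begin{proof}
Fix $x$, take a general point $x'\in\PP^2$, and expand
$$G(x+tx',y)=G_0(y)+tG_1(y)+t^2G_2(y)+t^3G_3(y).$$
By condition (3), the four cubic forms $G_j$ have no common zero. So the scheme
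$$\Lambda:=\{G_0=G_1=G_3=0\}\subset S_x$$
is disjoint from the surface $\{G_2=0\}$. It is therefore finite, of length $27$.

Since $x'$ is general, $G_3(y)=G(x',y)$ does not vanish at the finitely many points $y$ of condition (2). Hence $C_y$ is smooth at $x$ for all $y\in\Lambda$. The equation $G_1=0$ says that $x'$ is on the tangent line to $C_y$ at $x$. As $G_2\neq 0$, the equation $G_3=0$ then says that $x'$ is the residual point of intersection, which is simple. Thus $\Lambda$ is the scheme-theoretic fibre of $\tau_x$ over $x'$, and $\deg\tau_x=27$.

Now let $(x,y)\in X(k)$. By \cite[Theorem 1.2]{Ko02}, a geometrically integral cubic surface over a perfect field, which is not a cone and has a rational point, is unirational. So $S_x$ is unirational over $k$. Pull back the generic fibre of $X\to\PP^2$ by $\tau_x$. We get a smooth cubic surface $S'$ over $k(S_x)$, with the rational point given by $g|_{S_x}$. By Segre's theorem $S'$ is unirational over $k(S_x)$, and hence $X$ is unirational over $k$. The converse is clear, since $k$ is infinite.

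Over $\bar k$, choose $x$ general. Then $S_x$ is rational. Since $g$ is dominant, the given point of $S'$ lies on none of its $27$ lines. The classical construction with two successive tangent planes then gives a parametrization of $S'$ of degree $6$ (\cite[Theorem 29.4]{Man86}; see also \cite[Section 3]{COV15}). The total degree is $6\cdot 27=162$.
\end{proof}

\section{Some remarks on primitive maps and Ueno-type manifolds}

In this section $k$ is algebraically closed.

\begin{proof}[Proof of Theorem \ref{dynamics}]
By Lemma \ref{contract} we have $q<n$, and by Lemma \ref{invariant} all self-maps preserve $\sigma$. If they form a primitive set, then $q=0$, and $X$ is unirational by Lemma \ref{sweep}.

Conversely, let $X$ be unirational. Choose dominant maps $\alpha:X\dra\PP^n$ and $\beta:\PP^n\dra X$, and consider the self-maps
$$g_\gamma:=\beta\circ\gamma\circ\alpha,\qquad\gamma\in PGL_{n+1}(k).$$
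Let $\pi:X\dra B$ be a fibration with $0<\dim B<n$. Take a nonconstant $u\in k(B)$, and a nonzero vector $v$ tangent to the fibre of $\pi$ at a general point. The group $PGL_{n+1}$ is transitive on the nonzero tangent vectors of $\PP^n$. So for general $\gamma$ the derivative of $g_\gamma^*u$ along $v$ is nonzero, and $g_\gamma$ does not preserve $\pi$.
\end{proof}

Over a surface the criterion is simpler. In particular, Question \ref{q1} is equivalent to a question about self-maps.

\begin{proposition}
Let $X$ be rationally connected of dimension $\geq 3$, and let $\pi:X\dra B$ be a Segre fibration over a surface. Then $X$ is unirational if and only if some self-map does not preserve $\pi$.
\end{proposition}

\begin{proof}
One implication is part of Theorem \ref{dynamics}. If some self-map does not preserve $\pi$, then $F\neq k(B)$. As $F\subset k(B)$ is algebraically closed in $K$, we get $q\leq 1$. If $q=0$ we are done. If $q=1$, take $\Phi$, $\psi$ and $U$ as in Lemma \ref{sweep}. A rational curve $R$ through two general points meets $U$ and is not contracted by $\psi$. Then $\Phi$ maps $R\times\AAA^N$ dominantly to $X$.
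\end{proof}

Maps of degree greater than one cannot be dispensed with here. The general double cover of $(\PP^1)^3$ branched in multidegree $(4,4,2)$ is a standard conic bundle over $B=\PP^1\times\PP^1$, and its discriminant $\Delta$ satisfies $4K_B+\Delta\sim 0$. By Sarkisov's theorem \cite{Sa81}, all its birational self-maps preserve the conic bundle. Yet it is unirational, by Theorem \ref{products}.

We end with finite quotients of abelian varieties, whose rational connectedness was studied in \cite{KL09}.

\begin{proposition}
Let $A$ be an abelian variety, and let $\Gamma$ be a finite subgroup of $\operatorname{Aut}(A,0)$. Assume that $0$ and $A$ are the only abelian subvarieties stable under the normalizer of $\Gamma$. If $A/\Gamma$ has a Segre fibration with fibres of positive dimension, then $A/\Gamma$ is unirational.
\end{proposition}

\begin{proof}
Pull back to $A$ the form \eqref{omega} of $X=A/\Gamma$, and let $L_A\subset\Omega_A^q$ be the saturated subsheaf which it generates. Multiplication by $2$ descends to $X$. As in Lemma \ref{abelianfibre}, this gives $[2]^*L_A\cong L_A$, so $L_A$ is numerically trivial.

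A nonzero homomorphism $L_A\to\hol_A$ is then an isomorphism, so $L_A$ is generated by a translation invariant form. The components of the general fibres of $A\dra Z$ therefore have one and the same constant tangent space. Hence they are translates of an abelian subvariety $A'$.

By Lemma \ref{invariant}, $A'$ is stable under the normalizer of $\Gamma$. By Lemma \ref{contract}, $A'\neq 0$. So $A'=A$ and $q=0$.
\end{proof}

The assumption holds for all Ueno-type manifolds $X_{n,m}$: there $A$ is the $n$-th power of an elliptic curve, $\Gamma$ consists of scalars, and the normalizer contains $GL_n(\ZZ)$. Thus the unirationality of $X_{3,4}$ and of $X_{4,6}$ follows already from the existence of the conic bundle of \cite{COT14} and of the cubic surface bundle of \cite{COV15}, without finding a multisection of either.

\begin{thebibliography}{KMM92}

\bibitem[Ca92]{Ca92} F. Campana, \textit{Connexit\'e rationnelle des vari\'et\'es de Fano}, Ann. Sci. \'Ecole Norm. Sup. {\bf 25} (1992), 539--545.

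\bibitem[COT14]{COT14} F. Catanese, K. Oguiso, T. T. Truong, \textit{Unirationality of Ueno--Campana's threefold}, Manuscripta Math. {\bf 145} (2014), 399--406.

\bibitem[COV15]{COV15} F. Catanese, K. Oguiso, A. Verra, \textit{On the unirationality of higher dimensional Ueno-type manifolds}, Rev. Roumaine Math. Pures Appl. {\bf 60} (2015), 337--353.

\bibitem[CSS87]{CSS87} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, P. Swinnerton-Dyer, \textit{Intersections of two quadrics and Ch\^atelet surfaces. I}, J. Reine Angew. Math. {\bf 373} (1987), 37--107.

\bibitem[DJR26]{DJR26} J. Diller, L. Ji, E. Riedl, \textit{Nonexistence of degree two rational multisections of conic bundles over the plane}, arXiv:2609.00185.

\bibitem[GHS03]{GHS03} T. Graber, J. Harris, J. Starr, \textit{Families of rationally connected varieties}, J. Amer. Math. Soc. {\bf 16} (2003), 57--67.

\bibitem[HT00]{HT00} J. Harris, Yu. Tschinkel, \textit{Rational points on quartics}, Duke Math. J. {\bf 104} (2000), 477--500.

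\bibitem[Ko96]{Ko96} J. Koll\'ar, \textit{Rational curves on algebraic varieties}, Springer, Berlin, 1996.

\bibitem[Ko02]{Ko02} J. Koll\'ar, \textit{Unirationality of cubic hypersurfaces}, J. Inst. Math. Jussieu {\bf 1} (2002), 467--476.

\bibitem[KL09]{KL09} J. Koll\'ar, M. Larsen, \textit{Quotients of Calabi--Yau varieties}, in: Algebra, arithmetic, and geometry, Vol. II, Progr. Math. {\bf 270}, Birkh\"auser, 2009, 179--211.

\bibitem[KM17]{KM17} J. Koll\'ar, M. Mella, \textit{Quadratic families of elliptic curves and unirationality of degree 1 conic bundles}, Amer. J. Math. {\bf 139} (2017), 915--936.

\bibitem[KMM92]{KMM92} J. Koll\'ar, Y. Miyaoka, S. Mori, \textit{Rationally connected varieties}, J. Algebraic Geom. {\bf 1} (1992), 429--448.

\bibitem[KO17]{KO17} I. Krylov, T. Okada, \textit{Stable rationality of del Pezzo fibrations of low degree over projective spaces}, arXiv:1701.08372.

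\bibitem[La04]{La04} R. Lazarsfeld, \textit{Positivity in algebraic geometry II}, Springer, Berlin, 2004.

\bibitem[Man86]{Man86} Yu. I. Manin, \textit{Cubic forms}, second edition, North-Holland, Amsterdam, 1986.

\bibitem[Mas22a]{Mas22a} A. Massarenti, \textit{On the unirationality of quadric bundles}, arXiv:2204.08793.

\bibitem[Mas22b]{Mas22b} A. Massarenti, \textit{Quartic and quintic hypersurfaces with dense rational points}, arXiv:2212.14626.

\bibitem[MM21]{MM21} A. Massarenti, M. Mella, \textit{On the birational geometry of conic bundles over the projective space}, arXiv:2110.10057.

\bibitem[OT15]{OT15} K. Oguiso, T. T. Truong, \textit{Explicit examples of rational and Calabi--Yau threefolds with primitive automorphisms of positive entropy}, J. Math. Sci. Univ. Tokyo {\bf 22} (2015), 361--385.

\bibitem[Pi23]{Pi23} A. Pirutka, \textit{Cubic surface bundles and the Brauer group}, arXiv:2312.00144.

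\bibitem[STV14]{STV14} C. Salgado, D. Testa, A. V\'arilly-Alvarado, \textit{On the unirationality of del Pezzo surfaces of degree 2}, J. London Math. Soc. {\bf 90} (2014), 121--139.

\bibitem[Sa81]{Sa81} V. G. Sarkisov, \textit{Birational automorphisms of conic bundles}, Math. USSR Izv. {\bf 17} (1981), 177--202.

\bibitem[Seg43]{Seg43} B. Segre, \textit{A note on arithmetical properties of cubic surfaces}, J. London Math. Soc. {\bf 18} (1943), 24--31.

\bibitem[Zh09]{Zh09} D.-Q. Zhang, \textit{Dynamics of automorphisms on projective complex manifolds}, J. Differential Geom. {\bf 82} (2009), 691--722.

\end{thebibliography}

\end{document}
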